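\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.4cm]{geometry}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\A{\mathbb A}
\def\PP{\mathbb P}\def\EE{\mathbb E}
\def\eps{\varepsilon}\def\wt{\widetilde}
\def\le{\leqslant}\def\ge{\geqslant}
\def\bal{\boldsymbol\alpha}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\centerline{\textbf{Homogenization of non-symmetric convolution type operators}}
\centerline{\textbf{in random media of arbitrary contrast}}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{Abstract}

\medskip
In $\R^d$, $d\ge4$, we consider the operator
$$
(\A_\eps u)(x)=\eps^{-d-2}\int_{\R^d}a((x-y)/\eps)\,\mu(x/\eps,y/\eps)\,(u(x)-u(y))\,dy .
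$$
The kernel $a(z)$ is comparable to $(1+|z|)^{-d-\gamma}$ with $2<\gamma<2d/3$, so its second moment is finite. The coefficient $\mu$ is a stationary random field, built locally from independent variables, with $0<\mu_-\le\mu\le\mu_+$. We require no symmetry, no smallness of the disorder and no condition on the drift. We prove that $e^{-t\A_\eps}$ homogenizes at an algebraic rate, in a moving frame, to a non-degenerate diffusion, and that the associated jump process satisfies the quenched invariance principle. We also construct a positive stationary solution $q$ of the adjoint equation and approximate $(\A_\eps+I)^{-1}$, in an operator norm, by $(\A^0+\eps^{-1}\langle\bal,\nabla\rangle+I)^{-1}[q(\cdot/\eps)]$.

\bigskip
\noindent\textbf{Keywords}: convolution type operators, stochastic homogenization, non-self-adjoint operators, random walk in random environment, operator estimates.

\section*{Introduction}

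\noindent{\sl Studied problem and description of results}

For periodic $\mu$, Piatnitski, Sloushch, Suslina and Zhizhina \cite{PSSZ} proved that the resolvent of the non-symmetric operator $\A_\eps$ is close in norm to
\begin{equation}\label{approx}
(\A^0+\eps^{-1}\langle\bal,\nabla\rangle+I)^{-1}[q^\eps],\qquad \A^0=-\operatorname{div}g^0\nabla,\quad q^\eps(x)=q(x/\eps).
\end{equation}
Here $q$ spans the kernel of the adjoint periodic operator. The drift $\bal$ and the matrix $g^0$ are averages with respect to $q$.

We ask whether this picture survives when $\mu$ is random and independent of time. There is then no compact cell problem, and even the existence of $q$ is in question. In probabilistic terms, $-\A_1$ generates a non-reversible random walk in a random environment. Whether such walks are always diffusive in dimension $d\ge3$ is a long-standing problem.

We give a positive answer, for every strength of the disorder, when
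$$
a(z)\asymp(1+|z|)^{-d-\gamma},\qquad 2<\gamma<2d/3 .
$$
This range is non-empty for $d\ge4$. For $d\ge5$ it includes kernels with three finite moments, as assumed in \cite{PSSZ}. The main result, Theorem \ref{main}, provides a deterministic vector $\bal$ and a deterministic positive definite matrix $g^0$ with the following properties.
\begin{itemize}
\item[--] With overwhelming probability, solutions of the Cauchy problem for $\A_\eps$ with Lipschitz data differ by $O(\eps^{2\beta})$ from those for $\A^0$ in the frame $x-\bal t/\eps$.
\item[--] The quenched invariance principle holds.
\item[--] There is a positive stationary solution $q$ of the adjoint equation, and for every bounded domain $D$
$$
\EE\,\bigl\|(\A_\eps+I)^{-1}-(\A^0+\eps^{-1}\langle\bal,\nabla\rangle+I)^{-1}[q^\eps]\bigr\|_{L_\infty(\R^d)\to L_1(D)}\le C|D|\,\eps^{\beta/3}.
$$
\end{itemize}
The exponent $\beta>0$ depends only on $d$ and $\gamma$, and not on the contrast $\mu_+/\mu_-$.

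The tail of $a$ may have arbitrarily small amplitude. Thus \emph{every} nearest-neighbour walk on $\Z^d$, $d\ge4$, with bounded i.i.d.\ rates is diffusive once jumps at rate $\delta|z|^{-d-\gamma}$ are added, however small $\delta>0$ is (Corollary \ref{lattice}). The theorem does not cover $d=3$ or compactly supported kernels.

\medskip
\noindent{\sl Existing results for convolution type operators}

Periodic homogenization was established in \cite{PZ17} for reversible kernels and in \cite{PZ19} for non-symmetric ones. The operator estimate in the non-symmetric case is the result of \cite{PSSZ}. Higher order estimates for symmetric periodic kernels with power tails are given in \cite{CCKW}. Reversible stationary ergodic media were treated in \cite{PZ20}, where the invariant density is explicit. The papers \cite{PZ23,KPP} concern media that are random in time but periodic in space.

\medskip
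\noindent{\sl Existing results for walks in non-reversible random media}

Diffusive limits are known under additional hypotheses of several kinds:
\begin{itemize}
\item[--] the environment is balanced \cite{La} or divergence-free \cite{KT};
\item[--] the disorder is small and isotropic, and $d\ge3$ \cite{BK,SZ};
\item[--] a quantitative ballisticity condition holds \cite{Sz,RS};
\item[--] several coordinates of the walk do not feel the environment \cite{BSZ}.
\end{itemize}
The recent preprints \cite{OA1,OA2} prove the directional zero--one law and the ballisticity conjecture for nearest-neighbour walks. These statements do not describe the fluctuations of a walk that is transient in no direction.

The work closest to ours is \cite{BSZ}, from which we take the idea of exploiting a component of the motion that is independent of the medium. There this component produces cut times, after which the walk never meets its past. Here it consists of rare long jumps, and trajectories are allowed to intersect. To our knowledge, no diffusive limit was known for the class of media considered below.

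\subsection*{Methods}
About once in time $T$, the process makes a jump of length of order $T^{1/\gamma}$ that is independent of the medium. Let $F$ be the quenched expectation of a bounded observable of the piece of trajectory between two such jumps. We combine two facts.

First, this piece visits a given cell with averaged probability $O(T^{1-d/\gamma})$. Second, the sum of the influences of all cells on $F$ is at most $T^{1/2+o(1)}$ in \emph{every} environment. This follows from an energy inequality, which does not need self-adjointness. The decision tree inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS} bounds the variance of $F$ by the product of these two quantities, which is small when $\gamma<2d/3$. We apply that inequality to exponentials of $F$, in the manner of Herbst's argument and of \cite{Ch}, and get Gaussian concentration.

The same two-factor mechanism is known for monotone Boolean functions \cite{OSSS,OS}. Decision tree inequalities have also been used in statistical mechanics \cite{DRT}.

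The concentration estimate holds at all large scales and needs no induction hypothesis. Starting from the trivial ballistic bound, we use it to lower the exponent of the fluctuations step by step to $1/2$. If the effective matrix were degenerate, the same procedure would continue below the size of the long jumps, which is impossible. Finally, $q$ is constructed by a coupling argument.

\subsection*{Structure of the paper}
In \S1 we state the assumptions and cut trajectories into blocks. Self-averaging of one block is proved in \S2. The effective characteristics are constructed in \S3, and the semigroup is approximated in \S4. The main results are collected in \S5. Two appendices contain the decision tree inequality (\S6) and a comparison of occupation densities (\S7).

\subsection*{Notation}
We put $\Omega=[0,1)^d$. The symbol $[f]$ denotes multiplication by $f$, and $B(x,r)$ is a ball. For a signed measure $m$, $\|m\|=\sup_{|f|\le1}|\int f\,dm|$. The Kantorovich distance is $W_1(m,m')=\sup\int f\,d(m-m')$, the supremum being over $1$-Lipschitz $f$. Constants $C,c$ may depend on the law of the medium and on fixed exponents, but not on $T,t,\eps,x$ or the realization. The probability space is completed, so that suprema over $x$ of Borel functions are measurable.

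\section{The operator and its jump process}

\subsection{Assumptions}
Let $\omega=(\omega_k)_{k\in\Z^d}$ be i.i.d.\ variables with values in a standard Borel space. Their joint law is $\PP$, and $(S_k\omega)_j=\omega_{j+k}$. Let $a$ and $\mu(x,y)=\mu(x,y;\omega)$ be measurable. Throughout the paper we assume that
\begin{gather}
a_-(1+|z|)^{-d-\gamma}\le a(z)\le a_+(1+|z|)^{-d-\gamma},\qquad a_->0,\quad 2<\gamma<2d/3;\label{h1}\\
0<\mu_-\le\mu(x,y)\le\mu_+<\infty;\label{h2}\\
\mu(x+k,y+k;\omega)=\mu(x,y;S_k\omega),\qquad k\in\Z^d;\label{h3}\\
\mu(x,y;\omega)\ \text{depends only on those }\omega_k\text{ with }\min\{|k-x|,|k-y|\}\le\ell.\label{h4}
\end{gather}
Here $\ell$ is a fixed number. A random field $\zeta$ is called \emph{stationary} if $\zeta(x+k;\omega)=\zeta(x;S_k\omega)$ for $k\in\Z^d$.

Put $K(x,y)=a(x-y)\mu(x,y)$ and $\A=\A_1$. For fixed $\omega$, the operator $-\A$ generates a Markov process $X$ that jumps from $x$ to $dy$ at rate $K(x,y)\,dy$. Its law, expectation and transition kernel are denoted by $P_x$, $E_x$ and $P_t(x,\cdot)$, and $\|\cdot\|_p$ is the norm in $L_p(P_x)$.

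The process can be constructed by \emph{thinning}: jumps are proposed at rate $\mu_+a(x-y)\,dy$ and accepted with probability $K(x,y)/(\mu_+a(x-y))$. Summing the lengths of all proposals gives
\begin{equation}\label{crude}
\Bigl\|\sup_{s\le t}|X_s-x|\Bigr\|_p\le C_p(1+t),\qquad 1\le p<\gamma,
\end{equation}
for all $x$ and $\omega$.

\subsection{Runs and blocks}
Let $T$ be large and $\lambda=1/T$. Choose $L$ so that
$$
\varphi(z)=\tfrac12a_-\mu_-T\,(L+|z|)^{-d-\gamma}
$$
is a probability density. Then $L$ is a constant multiple of $T^{1/\gamma}$, and
\begin{equation}\label{phi}
\|\varphi\|_{L_\infty}\le CT^{-d/\gamma},\qquad \|\nabla\varphi\|_{L_1}\le CT^{-1/\gamma},\qquad \int|z|^p\varphi\,dz=C_pT^{p/\gamma}\quad(0<p<\gamma).
\end{equation}
The kernel $\wt K(x,y)=K(x,y)-\lambda\varphi(y-x)$ lies between $K/2$ and $K$. Let $\wt\A$ and $\wt X$ be the corresponding operator and process; \eqref{crude} holds for $\wt X$ too. The process $X$ follows the dynamics of $\wt X$, interrupted by \emph{marked jumps}. These occur at the times of an independent Poisson process of intensity $\lambda$, and their displacements are independent with density $\varphi$.

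A \emph{run} from $x$ is the path of $\wt X$ started at $x$ and observed up to an independent exponential time $\tau$ of mean $T$. A \emph{block} from $x$ is a jump to $x+U$, where $U$ has density $\varphi$, followed by a run. Thus $X$ consists of one run followed by successive blocks.

A bar denotes the \emph{annealed} mean, in which $\omega$ has law $\PP$ and the starting point is uniform in $\Omega$. Let $\Delta$ and $\tau$ be the displacement and the duration of a block. Put
\begin{equation}\label{vT}
v_T=T^{-1}\overline{\Delta},\qquad Z=\Delta-v_T\tau,\qquad \Sigma_T=T^{-1}\overline{Z\otimes Z}.
\end{equation}
Then $\overline Z=0$, and $|v_T|\le C$ by \eqref{crude}. We abbreviate $\Sigma_T(e)=\langle\Sigma_Te,e\rangle$.

\begin{lemma}\label{lower}
The annealed mean displacement of a run is $Tv_T$. For every unit vector $e$ we have $\Sigma_T(e)\ge cT^{2/\gamma-1}$.
\end{lemma}
\begin{proof}
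Given $U$, the point $x+U$ is uniform modulo $\Z^d$. By \eqref{h3}, under the annealed law the displacement and the duration of the subsequent run are independent of $U$, and are distributed as for a run started uniformly in $\Omega$. It remains to note that $U$ has mean zero and that $\langle e,U\rangle$ has variance $cT^{2/\gamma}$.
\end{proof}

\subsection{Stochastic domination}
We borrow a notation from random matrix theory \cite{EKY}. Let $\zeta_T$ be stationary fields bounded, for all $\omega$, by a fixed power of $T$. Let $b_T\ge T^{-C}$ be deterministic. We write $\zeta_T\prec b_T$, or $\zeta_T=O_\prec(b_T)$, if for all $\eta,M>0$
$$
\PP\Bigl(\sup_{x\in\Omega}|\zeta_T(x)|>T^\eta b_T\Bigr)\le C_{\eta,M}T^{-M}\qquad\text{for large }T.
$$
For deterministic $\zeta_T$ this means $|\zeta_T|\le T^{o(1)}b_T$. Note that if $\zeta_T\prec T^{\nu}$ for all $\nu>\nu_0$, then $\zeta_T\prec T^{\nu_0}$. Two consequences of $\zeta_T\prec b_T$ will be used repeatedly.

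\smallskip
(D1) The supremum may be taken over $|x|\le T^{M'}$ for any fixed $M'$, by the union bound. Also, $\EE\sup_\Omega|\zeta_T|^r\prec b_T^r$ for each $r\ge1$.

\smallskip
(D2) If $\Xi$ is a random point with $E_x|\Xi-x|\le T^{C}$ for all $x$ and $\omega$, then $\|\zeta_T(\Xi)\|_r\prec b_T$ for each $r\ge1$, uniformly over such $\Xi$. Indeed, on $\{|\Xi-x|\le T^{M'}\}$ we use (D1). The complement has probability at most $T^{C-M'}$, and $M'$ is arbitrary.

\section{Self-averaging of a block}

Fix $\xi\in\R^d$ and $\theta\in\R$; the estimates in \S\S2.1, 2.2 are uniform in both. For a run from $x$ put
$$
u(x)=E_x\exp\bigl(i\langle\xi,\wt X_\tau\rangle+i\theta\tau\bigr),\qquad F(\omega)=\int\varphi(x)u(x)\,dx .
$$
Then $|u|\le1$ and $(\lambda-i\theta+\wt\A)u=\lambda e_\xi$, where $e_\xi(x)=e^{i\langle\xi,x\rangle}$. Let $G$ be the density of the expected occupation measure of a run whose starting point has density $\varphi$. That is,
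\begin{equation}\label{G}
\int Gh\,dx=\int\varphi\,(\lambda+\wt\A)^{-1}h\,dx\quad\text{for bounded }h,\qquad \int G\,dx=T .
\end{equation}

\subsection{The total influence}
\begin{lemma}\label{infl}
For every $\eta>0$ there are functions $I_k(\omega)\ge0$ such that, for all $\omega$,
$$
\sum_{k\in\Z^d}I_k(\omega)\le C_\eta T^{1/2+\eta},
$$
and $|F(\omega)-F(\omega')|\le I_k(\omega)+C_\eta T^{-7}$ whenever $\omega$ and $\omega'$ differ only at $k$.
\end{lemma}
\begin{proof}
Put $\mathcal E(x)=\int\wt K(x,y)|u(y)-u(x)|^2dy$. We have $\wt\A|u|^2=2\operatorname{Re}(\bar u\,\wt\A u)-\mathcal E$. The equation for $u$ then gives
$$
\mathcal E+(\lambda+\wt\A)|u|^2=\lambda\bigl(2\operatorname{Re}(\bar ue_\xi)-|u|^2\bigr)\le\lambda .
$$
Integrating against $G$ and using \eqref{G}, we get $\int G\mathcal E\,dx\le1$. Since $a(x-y)\le C\wt K(x,y)$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{energy}
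\iint G(x)a(x-y)|u(y)-u(x)|\,dx\,dy\le CT^{1/2}.
\end{equation}

Let primes refer to $\omega'$. By \eqref{h4}, the kernels $\wt K$ and $\wt K'$ differ only on the set $\Pi_k$ of pairs $(x,y)$ with at least one point within distance $\ell$ of $k$. We have
$$
u'-u=(\lambda-i\theta+\wt\A')^{-1}(\wt\A-\wt\A')u,\qquad |(\lambda-i\theta+\wt\A')^{-1}h|\le(\lambda+\wt\A')^{-1}|h| .
$$
Hence
$$
|F(\omega')-F(\omega)|\le\mu_+\iint_{\Pi_k}G'(x)a(x-y)|u(y)-u(x)|\,dx\,dy .
$$
By Proposition \ref{green} in Appendix II, $G'\le C_\eta T^\eta G+\psi$ with $\|\psi\|_{L_1}\le C_\eta T^{-7}$. So we may take
$$
I_k=\mu_+C_\eta T^\eta\iint_{\Pi_k}G(x)a(x-y)|u(y)-u(x)|\,dx\,dy .
$$
Each pair $(x,y)$ lies in a bounded number of the sets $\Pi_k$. The bound on $\sum I_k$ thus follows from \eqref{energy}.
\end{proof}

\subsection{The explored cells}
Simulate by thinning a run whose starting point has density $\varphi$. The starting point, the time $\tau$, the proposals and the uniform variables used for acceptance are independent of $\omega$. To decide on a proposal from $x$ to $y$, we \emph{query} the variables $\omega_k$ with $(x,y)\in\Pi_k$ that have not been queried before. Let $\delta_k$ be the probability, averaged over $\omega$, that $\omega_k$ is ever queried.

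\begin{lemma}\label{reveal}
We have $\sup_k\delta_k\le CT^{1-d/\gamma}$ and $\sum_k\delta_k\le CT$.
\end{lemma}
\begin{proof}
Counting the proposals in $\Pi_k$ gives
$$
\delta_k\le C\int\EE G(x)\,(1+|x-k|)^{-d-\gamma}dx .
$$
The second bound follows from $\int G=T$. Let $\mathcal G(x,\cdot)$ be the expected occupation measure of a run from $x$. By stationarity, for every $j\in\Z^d$,
$$
\EE\int_{j+\Omega}G\,dx\le\|\varphi\|_{L_\infty}\sum_{n\in\Z^d}\int_\Omega\EE\,\mathcal G(x,j-n+\Omega)\,dx=\|\varphi\|_{L_\infty}T .
$$
Together with \eqref{phi} this gives the first bound.
\end{proof}

\subsection{Concentration}
Put
\begin{equation}\label{b}
b=\min\Bigl\{\frac d{2\gamma}-\frac34,\ \frac1\gamma\Bigr\}.
\end{equation}
The assumption $\gamma<2d/3$ says that $b>0$. It is used only in this way.

\begin{proposition}\label{conc}
Let $\xi=\xi_T$ be deterministic with $|\xi|\le T^{-1/\gamma}$. Let $\chi_T(x)$ be the expectation of $e^{i\langle\xi,Z\rangle}$ for a block from $x$, and $\overline{\chi_T}$ its annealed mean. Then $\chi_T-\overline{\chi_T}\prec T^{-b}$.
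\end{proposition}
\begin{proof}
Take $\theta=-\langle\xi,v_T\rangle$. Then $\chi_T(x)=e^{-i\langle\xi,x\rangle}\int\varphi(y-x)u(y)\,dy$ and $\chi_T(0)=F$. By \eqref{phi}, $|\chi_T(x)-F|\le CT^{-1/\gamma}$ on $\Omega$. So it suffices to estimate $F-\EE F$.

The simulation of \S2.2 outputs the variable $\exp(i\langle\xi,\wt X_\tau\rangle+i\theta\tau)$, whose conditional mean given $\omega$ is $F$. Apply Proposition \ref{tree} in Appendix I to its real and imaginary parts. By Lemmas \ref{infl} and \ref{reveal}, the parameter in that proposition satisfies
$$
s^2\le C_\eta T^{1-d/\gamma}T^{1/2+\eta}+C_\eta T^{-6}\le C_\eta T^{-2b+\eta}.
$$
Therefore $\PP(|F-\EE F|>T^{-b+\eta})\le4\exp(-c_\eta T^{\eta})$.
\end{proof}

\section{The effective characteristics}

We use the constants
$$
p_0=\min\{3,1+\gamma/2\},\qquad \kappa=b\Bigl(1-\frac2{p_0}\Bigr),\qquad \delta_0=\kappa\Bigl(\frac12-\frac1{p_0}\Bigr).
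$$
They depend only on $d$ and $\gamma$, and $2<p_0<\gamma$, $0<\delta_0<\kappa<1$.

Fix a unit vector $e$ and $p\in[p_0,\gamma)$. For $\nu\in(1/p,1]$, consider the following property of a run from $x$:
$$
\mathrm H(\nu):\qquad\Bigl\|\sup_{s\le\tau}\bigl|\langle e,\wt X_s-x-v_Ts\rangle\bigr|\Bigr\|_p\prec T^\nu .
$$
By \eqref{crude}, $\mathrm H(1)$ holds.

\subsection{Moments of one block}
For a block from $x$, let $m(x)$ and $w(x)$ be the expectations of $\langle e,Z\rangle$ and $\langle e,Z\rangle^2$. Let $Z^*$ be the supremum over the block of $|\langle e,\text{displacement}-v_T\cdot\text{elapsed time}\rangle|$.

\begin{lemma}\label{one}
Under $\mathrm H(\nu)$,
$$
\|Z^*\|_p\prec T^\nu,\qquad \Sigma_T(e)\prec T^{2\nu-1},\qquad m\prec T^{\nu-\kappa},\qquad w-T\Sigma_T(e)\prec T^{2\nu-\kappa}.
$$
\end{lemma}
\begin{proof}
The first bound follows from \eqref{phi}, the inequality $\nu>1/\gamma$, and (D2) with $\Xi=x+U$. The second follows from the first and (D1).

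Take $\xi=re$ with $r=T^{-\nu-b/p_0}$. Since $2<p_0\le3$, Taylor's formula gives
$$
\bigl|\chi_T-1-irm+\tfrac12r^2w\bigr|\le Cr^{p_0}\|Z^*\|_p^{p_0}\prec T^{-b}.
$$
The same bound holds for the annealed means, and $\overline m=0$, $\overline w=T\Sigma_T(e)$. By Proposition \ref{conc}, $rm\prec T^{-b}$ and $r^2(w-T\Sigma_T(e))\prec T^{-b}$. These imply the last two bounds.
\end{proof}

\subsection{Sums of blocks}
We use the Burkholder--Rosenthal inequality \cite[Theorem 21.1]{Bu}. If $p\ge2$ and $M_j=\sum_{i<j}D_i$ is a martingale with $E(D_i\mid\mathcal F_i)=0$, then
\begin{equation}\label{BR}
\Bigl\|\max_{j\le n}|M_j|\Bigr\|_p\le C_p\Bigl\|\sum_{i<n}E(D_i^2\mid\mathcal F_i)\Bigr\|_{p/2}^{1/2}+C_p\Bigl(\sum_{i<n}\|D_i\|_p^p\Bigr)^{1/p}.
\end{equation}

\begin{lemma}\label{many}
Assume $\mathrm H(\nu)$. Let $0<\sigma\le\kappa$ and $Y_s=\langle e,X_s-x-v_Ts\rangle$. Then, uniformly in $t\in[\frac14T^{1+\sigma},T^{1+\sigma}]$,
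\begin{align}
\Bigl\|\sup_{s\le t}|Y_s|\Bigr\|_p&\prec(t\Sigma_T(e))^{1/2}+T^{\nu+\sigma/p},\label{ma}\\
E_xY_t&\prec T^{\nu+\sigma/p},\label{mb}\\
E_xY_t^2-t\Sigma_T(e)&\prec T^{2\nu+\sigma(1/2+1/p)}.\label{mc}
\end{align}
\end{lemma}
\begin{proof}
Let $\tau_0<\tau_1<\dots$ be the times of the marked jumps and $x_i=X_{\tau_i-}$. Let $\mathcal F_i$ be generated by $\tau_0,\dots,\tau_i$ and the path before $\tau_i$. Given $\mathcal F_i$, the path from $\tau_i-$ to $\tau_{i+1}-$ is a block from $x_i$. Denote its supremum by $Z_i^*$, and that of the initial run by $Z^*_{-1}$. The variables
$$
D_i=Y_{\tau_{i+1}-}-Y_{\tau_i-}-m(x_i)
$$
are martingale differences with conditional variances $w(x_i)-m(x_i)^2$. Put $M_j=\sum_{i<j}D_i$.

The stopping time $J=\min\{i:\tau_i>t\}$ is Poisson with mean $N=t/T\asymp T^\sigma$. Put $n=\lceil2N\rceil$, so that $P_x(J>n)\le e^{-cN}$. On $\{J\le n\}$,
\begin{gather*}
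\sup_{s\le t}|Y_s|\le\max_{j\le n}|M_j|+R,\qquad |Y_t-M_{J\wedge n}|\le R,\\
R=3Z^*_{-1}+\sum_{i<n}|m(x_i)|+2\max_{i<n}Z_i^* .
\end{gather*}
The event $\{J>n\}$ contributes less than any power of $T$ to all the norms below. This follows from H\"older's inequality and \eqref{crude} with an exponent in $(p,\gamma)$.

Apply Lemma \ref{one} and (D2) with $\Xi=x_i$. Since $\sigma\le\kappa$,
$$
\|R\|_p\prec T^\nu+NT^{\nu-\kappa}+N^{1/p}T^\nu\prec T^{\nu+\sigma/p},
\qquad
\sum_{i<n}\bigl\|w(x_i)-m(x_i)^2-T\Sigma_T(e)\bigr\|_{p/2}\prec T^{2\nu}.
$$
Also $\|D_i\|_p\prec T^\nu$. Now \eqref{BR} gives \eqref{ma}.

By optional stopping, $E_xM_{J\wedge n}=0$, which gives \eqref{mb}. Similarly,
$$
E_xM_{J\wedge n}^2=T\Sigma_T(e)\,E_x(J\wedge n)+O_\prec(T^{2\nu})=t\Sigma_T(e)+O_\prec(T^{2\nu}).
$$
In particular $\|M_{J\wedge n}\|_2\prec T^{\nu+\sigma/2}$. Together with $\|Y_t-M_{J\wedge n}\|_2\prec T^{\nu+\sigma/p}$, this yields \eqref{mc}.
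\end{proof}

\subsection{The exponent of the fluctuations}
\begin{lemma}\label{improve}
Assume $\mathrm H(\nu)$. Let $0<\sigma\le\kappa$, and suppose that $\Sigma_T(e)\prec T^{2\nu-1-\delta}$ for some $\delta\ge0$. Then $\mathrm H(\nu')$ holds with
$$
\nu'=\frac{\nu+\max\{(\sigma-\delta)/2,\ \sigma/p\}}{1+\sigma}.
$$
\end{lemma}
\begin{proof}
Given a large $T'$, define $t$ and $T$ by $t=T^{1+\sigma}=T'\log^2T'$. A run with parameter $T'$ is the part of $X$ preceding its first $T'$-marked jump. Its duration $\tau'$ exceeds $t$ with probability $\exp(-\log^2T')$, and this event is negligible as in the previous proof. By \eqref{ma}, such a run satisfies
$$
\Bigl\|\sup_{s\le\tau'}|\langle e,\wt X_s-x-v_Ts\rangle|\Bigr\|_p\prec (T')^{\nu'}.
$$
Take the annealed mean at $s=\tau'$ and use Lemma \ref{lower}. This gives $T'\langle e,v_{T'}-v_T\rangle\prec(T')^{\nu'}$. Since $\|\tau'\|_p\le CT'$, we may replace $v_T$ by $v_{T'}$ in the last display.
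\end{proof}

\begin{corollary}\label{half}
Property $\mathrm H(1/2)$ holds for all $e$ and all $p\in[p_0,\gamma)$.
\end{corollary}
\begin{proof}
By Lemma \ref{one}, Lemma \ref{improve} applies with $\delta=0$ and $\sigma=\kappa$. It replaces $\nu$ by $(\nu+\kappa/2)/(1+\kappa)$. Starting from $\nu=1$, the iterates decrease to $1/2$.
\end{proof}

\subsection{The effective drift and the effective matrix}
\begin{lemma}\label{limit}
\end{lemma}
```

Correction to the last two lines of source above: the subsection continues as follows, replacing them.

```latex
\begin{lemma}\label{limit}
The limits $v=\lim v_T$ and $\Sigma=\lim\Sigma_T$, as $T\to\infty$, exist. If $\mathrm H(\nu)$ holds with $1/p<\nu\le1/2$, then
\begin{equation}\label{rates}
\langle e,v_T-v\rangle\prec T^{\nu-1-\kappa+\kappa/p},\qquad \Sigma_T(e)-\Sigma(e)\prec T^{2\nu-1-\delta_0}.
\end{equation}
\end{lemma}
\begin{proof}
Let $T\le T_1\le2T$ and $t=T^{1+\kappa}$. Lemma \ref{many} with $\sigma=\kappa$ applies at this $t$ to both $T$ and $T_1$. We obtain two approximations of the mean of $\langle e,X_t\rangle$ under $P_0$, and two of its variance. All four hold simultaneously with positive probability. Hence the deterministic quantities satisfy
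$$
t\langle e,v_T-v_{T_1}\rangle\prec T^{\nu+\kappa/p},\qquad t\bigl(\Sigma_T(e)-\Sigma_{T_1}(e)\bigr)\prec T^{2\nu+\kappa(1/2+1/p)}.
$$
After division by $t$ the exponents are negative, and $\kappa(1/2-1/p)\ge\delta_0$. Summing over $T,2T,4T,\dots$ gives the convergence in direction $e$, and \eqref{rates}. By Corollary \ref{half}, this applies to every $e$.
\end{proof}

\begin{proposition}\label{positive}
The matrix $\Sigma$ is positive definite.
\end{proposition}
\begin{proof}
Suppose that $\Sigma(e)=0$. Choose $p\in[p_0,\gamma)$ with $2/p-\delta_0<2/\gamma$. If $\mathrm H(\nu)$ holds with $1/p<\nu\le1/2$, then $\Sigma_T(e)\prec T^{2\nu-1-\delta_0}$ by \eqref{rates}. Lemma \ref{improve} with $\sigma=\delta=\delta_0$ then replaces $\nu$ by $(\nu+\delta_0/p)/(1+\delta_0)$.

Starting from $1/2$, the iterates decrease to $1/p$. Hence $\Sigma_T(e)\prec T^{2/p-1-\delta_0}$. This contradicts Lemma \ref{lower}.
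\end{proof}

From now on $p=p_0$, $\delta=\delta_0/(1+\kappa)$, and $\prec$ refers to the parameter $t\to\infty$.

\begin{proposition}\label{moments}
The centred displacement $V_t=X_t-x-vt$ satisfies
$$
E_xV_t\prec t^{1/2-\delta},\qquad E_x(V_t\otimes V_t)-t\Sigma\prec t^{1-\delta},\qquad \|V_t\|_p\prec t^{1/2}.
$$
\end{proposition}
\begin{proof}
Put $t=T^{1+\kappa}$, so that $T^{-\delta_0}=t^{-\delta}$ and $T^{1/2+\kappa/p}=t^{1/2-\delta}$. Combine Lemma \ref{many}, for $\nu=1/2$ and $\sigma=\kappa$, with \eqref{rates}. Do this for the coordinate directions and their normalized pairwise sums.
\end{proof}

\section{Approximation of the semigroup}

Let $\Gamma_t(x,\cdot)$ be the Gaussian measure with mean $x+vt$ and covariance $t\Sigma$. We write $\Gamma_t(x,y)$ for its density. Put
$$
\beta=\frac{\delta\,(p-2)}{8p}.
$$

\subsection{Lipschitz data}
\begin{theorem}\label{W1}
We have $W_1(P_t(x,\cdot),\Gamma_t(x,\cdot))\prec t^{1/2-2\beta}$.
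\end{theorem}
\begin{proof}
We use Lindeberg's method. Put $n=\lfloor t^{\delta/2}\rfloor$, $h=t/n$ and $\rho=n^{-(p-2)/(2p)}$. Let $f$ be $1$-Lipschitz. Mollifying $f$ at scale $r=\rho\sqrt t$ changes it by at most $Cr$. The result $f_r$ satisfies $\|\nabla^jf_r\|_{L_\infty}\le Cr^{1-j}$ for $j=1,2,3$, and so does $\Gamma_sf_r$ for every $s$.

For a function $\Phi$ with these bounds, the remainder in the second order Taylor formula with increment $z$ is at most $Cr^{1-p}|z|^p$. Expand $\Phi$ at $y+vh$ and use Proposition \ref{moments}. This gives
$$
\sup_\Phi|(P_h-\Gamma_h)\Phi(y)|\prec h^{1/2-\delta}+r^{-1}h^{1-\delta}+r^{1-p}h^{p/2}.
$$
Insert this into the identity $P_t-\Gamma_t=\sum_{j<n}P_{jh}(P_h-\Gamma_h)\Gamma_{t-(j+1)h}$, and apply (D2) with $\Xi=X_{jh}$. We obtain
$$
t^{-1/2}\,W_1(P_t(x,\cdot),\Gamma_t(x,\cdot))\prec\rho+n^{1/2}h^{-\delta}+\rho^{-1}h^{-\delta}+n^{1-p/2}\rho^{1-p}.
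$$
The first and last terms are equal and are $O(t^{-2\beta})$. Since $h\ge t^{1/2}$ and $\rho^{-1}\le n^{1/2}$, the other two are $O(t^{-\delta/4})$, which is smaller.
\end{proof}

\subsection{Regularity for bounded data}
\begin{lemma}\label{couple}
We have
$$
\zeta_t(y):=\sup_{|y'-y|\le t^{1/2-\beta/2}}\|P_t(y,\cdot)-P_t(y',\cdot)\|\prec t^{-\beta/4}.
$$
\end{lemma}
\begin{proof}
Put $\rho=t^{1/(16\gamma+4)}$ and let $y\in\Omega$. By Theorem \ref{W1} and (D1), outside an event of probability $O(t^{-M})$, with $M$ arbitrary,
\begin{equation}\label{good}
W_1(P_h(z,\cdot),\Gamma_h(z,\cdot))\le h^{1/2-\beta}\qquad\text{for all integers }h\in[\rho^2,t]\text{ and all }|z|\le t^3 .
\end{equation}
Fix such an $\omega$. We move two particles, started at $y$ and $y'$, with a common clock. The step depends on their current distance $D$. The couplings below can be chosen measurably \cite[Corollary 5.22]{Vi}.

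(i) Let $D>\rho$. Advance the clock by $h=\lceil(AD)^2\rceil$, where $A$ is a large constant. Under the maximal coupling of the two Gaussian measures, the square root of the distance has mean at most $Ch^{1/4}D/\sqrt h\le CA^{-1/2}D^{1/2}$. By \eqref{good} and Jensen's inequality, the particles can be coupled so that their new distance $D'$ satisfies
$$
E\,D'^{1/2}\le CA^{-1/2}D^{1/2}+2h^{1/4-\beta/2}\le\tfrac12D^{1/2}.
$$
The last inequality holds once $A$ is fixed and $t$ is large.

(ii) Let $0<D\le\rho$. Advance the clock by $1$ and use the maximal coupling. Since $P_1(z,dz')\ge c\,a(z-z')\,dz'$, the particles meet with probability at least $c\rho^{-\gamma}$. In any case $E\,D'^{1/2}\le C\rho^{1/2}$, by \eqref{crude}.

We stop when the particles meet. We also stop, and declare failure, in three cases: $n=\lceil\rho^{2\gamma}\rceil$ steps of type (ii) have been made; a particle is outside $B(0,t^3)$; the next step would take the clock beyond $t$. For bounded $f$, the value of $P_{t-\text{clock}}f$ at either particle is a martingale. Hence $\|P_t(y,\cdot)-P_t(y',\cdot)\|$ is at most twice the probability of failure.

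The first two cases have probabilities at most $e^{-c\rho^\gamma}$ and $Ct^{-2}$. Let $\Theta$ be the total duration of all steps, including a cancelled one. A series of steps of type (i) started at distance $D$ has a duration whose fourth root has mean at most $C\sum_j2^{-j}D^{1/2}$. The fourth root is subadditive, so
$$
E\,\Theta^{1/4}\le C\bigl(|y-y'|^{1/2}+n\rho^{1/2}\bigr)\le C\bigl(t^{1/4-\beta/4}+t^{1/8}\bigr).
$$
By Markov's inequality, the third case has probability at most $Ct^{-\beta/4}$.
\end{proof}

\subsection{The stationary solution of the adjoint equation}
\begin{theorem}\label{density}
There is a stationary field $q>0$ with $\A^*q=0$ and $\EE\int_\Omega q\,dx=1$ such that
$$
\EE\,\bigl\|P_t(x,dz)-\Gamma_t(x,z)q(z)\,dz\bigr\|\le C(1+t)^{-\beta/6},\qquad t>0,\quad x\in\R^d .
$$
\end{theorem}
\begin{proof}
The operator $\A^*$ is bounded on the Banach space of stationary fields with norm $|\!|\!|\zeta|\!|\!|=\EE\int_\Omega|\zeta|\,dx$. Put $q_m=e^{-m\A^*}1\ge0$, so that $\int fq_m\,dz=\int P_mf\,dy$ for $f\ge0$. By stationarity, $|\!|\!|q_m|\!|\!|=1$.

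Let $t$ be large and $t^{1-\beta/2}\le m\le2t^{1-\beta/2}$. We claim that
\begin{equation}\label{qm}
\EE\,\|P_t(x,dz)-\Gamma_t(x,z)q_m(z)\,dz\|\le Ct^{-\beta/5}.
\end{equation}

\emph{Step 1.} Couple $X_{t-m}$ optimally, in the sense of $W_1$, with a point of law $\Gamma_{t-m}(x,\cdot)$. By Theorem \ref{W1}, their distance exceeds $t^{1/2-3\beta/4}$ with probability $O_\prec(t^{-\beta/4})$. Note that $t^{1/2-3\beta/4}\le m^{1/2-\beta/2}$. Lemma \ref{couple} and (D2) give
$$
\|P_t(x,\cdot)-\Gamma_{t-m}P_m(x,\cdot)\|\le O_\prec(t^{-\beta/4})+E_x\zeta_m(X_{t-m})\prec m^{-\beta/4}.
$$

\emph{Step 2.} By the definition of $q_m$, the distance between the measures $\Gamma_{t-m}P_m(x,dz)$ and $\Gamma_t(x,z)q_m(z)\,dz$ is at most
$$
\int E_y\bigl|\Gamma_{t-m}(x,y)-\Gamma_t(x,y+vm+V_m)\bigr|\,dy,\qquad V_m=X_m-y-vm .
$$
For Gaussian densities and $t\ge1$,
\begin{gather*}
\int|\Gamma_{t-m}(x,y)-\Gamma_t(x,y+vm)|\,dy\le Cm/t,\\
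\sum_{k\in\Z^d}|\Gamma_t(x,z+k)-\Gamma_t(x,z+k+V)|\le C|V|/\sqrt t .
\end{gather*}
The law of $V_m$ averaged over $\omega$ is periodic in $y$, and $\EE E_y|V_m|\le C\sqrt m$ by Theorem \ref{W1}. So the expected distance is at most $C\sqrt{m/t}\le Ct^{-\beta/4}$. Together with Step 1 this proves \eqref{qm}.

\emph{Step 3.} For large $t$, the periodization of $\Gamma_t(x,\cdot)$ lies between $1/2$ and $2$. Hence $\EE\int\Gamma_t(x,z)|\zeta(z)|\,dz$ is comparable to $|\!|\!|\zeta|\!|\!|$ for stationary $\zeta$. Applying \eqref{qm} twice, we get
$$
|\!|\!|q_m-q_{m'}|\!|\!|\le Cm^{-\beta/5},\qquad m\le m'\le2m .
$$
Thus $q_m$ converges to a field $q\ge0$ with $|\!|\!|q|\!|\!|=1$ and $|\!|\!|q-q_m|\!|\!|\le Cm^{-\beta/5}$. The limit is invariant under $e^{-s\A^*}$, so $\A^*q=0$. With \eqref{qm}, this gives the estimate of the theorem for large $t$.

The equation $\A^*q=0$ reads
$$
q(x)\int K(x,y)\,dy=\int K(y,x)q(y)\,dy .
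$$
It shows that $\EE q$ is a bounded function, which settles bounded $t$. It also shows that $q>0$ unless $q$ vanishes identically. The latter event is shift invariant and $|\!|\!|q|\!|\!|=1$, so it has probability zero by ergodicity.
\end{proof}

\section{Homogenization of convolution type operators in random media}

\subsection{Main results}
Define the \emph{effective drift}, the \emph{effective matrix} and the \emph{effective operator} by
$$
\bal=-v,\qquad g^0=\tfrac12\Sigma,\qquad \A^0=-\operatorname{div}g^0\nabla,
$$
where $v$ and $\Sigma$ are the limits of the quantities in \eqref{vT}. Let $q$ be as in Theorem \ref{density}, and $q^\eps(x)=q(x/\eps)$.

\begin{theorem}\label{main}
Let conditions \eqref{h1}--\eqref{h4} hold. Then $\bal$ and $g^0$ are deterministic and $g^0$ is positive definite. With $\beta=\beta(d,\gamma)>0$, the following statements are true.

$1^\circ$. Let $t>0$, $M>0$ and $0<\eps\le1$. With probability at least $1-C_{t,M}\eps^M$, every bounded Lipschitz function $f$ satisfies
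$$
\sup_{|x|\le\eps^{-M}}\bigl|(e^{-t\A_\eps}f)(x)-(e^{-t\A^0}f)(x-\bal t/\eps)\bigr|\le\eps^{2\beta}\|\nabla f\|_{L_\infty}.
$$

$2^\circ$. For $\PP$-almost every $\omega$ and every $x$, the process $\eps(X_{t/\eps^2}-x)+\bal t/\eps$ converges in law under $P_x$, in the Skorokhod space, to the Brownian motion with covariance $2g^0$.

$3^\circ$. For every bounded measurable $D\subset\R^d$ and $0<\eps\le1$,
$$
\EE\,\bigl\|(\A_\eps+I)^{-1}-(\A^0+\eps^{-1}\langle\bal,\nabla\rangle+I)^{-1}[q^\eps]\bigr\|_{L_\infty(\R^d)\to L_1(D)}\le C|D|\,\eps^{\beta/3}.
$$
\end{theorem}
\begin{proof}
Positive definiteness is Proposition \ref{positive}. The scaling $x\mapsto x/\eps$ turns $e^{-t\A_\eps}$ into $P_{t/\eps^2}$. It turns the semigroup of $\A^0+\eps^{-1}\langle\bal,\nabla\rangle$ into $\Gamma_{t/\eps^2}$. Statement $1^\circ$ is therefore Theorem \ref{W1} combined with (D1).

Write the resolvents as Laplace transforms and apply Theorem \ref{density}. The left-hand side in $3^\circ$ is at most
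$$
C|D|\int_0^\infty e^{-t}(1+t/\eps^2)^{-\beta/6}dt\le C|D|\,\eps^{\beta/3}.
$$

We turn to $2^\circ$. By Theorem \ref{W1} and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{as}
W_1(P_h(y,\cdot),\Gamma_h(y,\cdot))\le Ch^{1/2-\beta}\qquad\text{for all large }h\text{ and all }|y|\le h^8 .
\end{equation}
Here we first take integer $h$ and then use \eqref{crude}. Also by \eqref{crude}, the process stays in $B(0,\eps^{-4})$ up to time $S/\eps^2$ with probability tending to one, for every fixed $S$. The Markov property and \eqref{as} now give the convergence of finite-dimensional distributions.

For tightness we use Aldous' criterion \cite{Al}. Given tight marginals, it suffices that increments over time intervals $[\sigma_\eps,\sigma_\eps+s_\eps]$ tend to zero in probability, for bounded stopping times $\sigma_\eps$ and numbers $s_\eps\to0$. Put $h=s_\eps/\eps^2$. Using \eqref{as} if $h\ge\eps^{-1/2}$ and \eqref{crude} otherwise, we get
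$$
\sup_{|y|\le\eps^{-4}}\eps\,E_y|X_h-y-vh|\le C(s_\eps^{1/2}+\eps^{1/2})\to0 .
$$
The strong Markov property completes the proof.
\end{proof}

\begin{corollary}\label{lattice}
Let $2<\gamma<2d/3$. Consider the continuous time walk on $\Z^d$ that jumps from $k$ to $k+z$ at rate $c_k(z)$. Suppose that the families $(c_k(z))_{z\ne0}$, $k\in\Z^d$, are i.i.d., and that
$$
c_-|z|^{-d-\gamma}\le c_k(z)\le c_+|z|^{-d-\gamma}
$$
with constants $0<c_-\le c_+<\infty$. Then the walk satisfies the quenched invariance principle with a deterministic velocity and a deterministic non-degenerate covariance.
\end{corollary}
\begin{proof}
Put $c_k(0)=1$, $a(z)=(1+|z|)^{-d-\gamma}$ and $K(x,y)=c_{\lfloor x\rfloor}(\lfloor y\rfloor-\lfloor x\rfloor)$. Then $\mu(x,y)=K(x,y)/a(x-y)$ satisfies \eqref{h2}--\eqref{h4}, and $\lfloor X\rfloor$ is the given walk.
\end{proof}

\subsection{Concluding remarks}
$ $

1. The tail of $a$ produces jumps of size about $t^{1/\gamma}\ll\sqrt t$ by time $t$, so these jumps are invisible in the limit. Their main role is to spread the starting point of each block. The constants depend on $a_-$, and we do not know how to let the amplitude of the tail tend to zero.

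2. Two independent trajectories of length $T$, started at random in a volume $T^{d/\gamma}$, meet with probability $O(T^{2-d/\gamma})$. An argument based on their being disjoint would need $\gamma<d/2$, which excludes $d=4$. The threshold $2d/3$ comes from the product of $T^{1-d/\gamma}$ and $T^{1/2}$. For monotone Boolean functions the analogous exponent is optimal up to logarithms \cite{BSW}. So we expect that reaching $d=3$ will need further information on the process.

3. The exponent $\beta$ has not been optimized. The norm in $3^\circ$ is weaker than the $L_2(\R^d)$ operator norm available in the periodic case \cite{PSSZ}.

\section{Appendix I. A concentration inequality for decision trees}

Consider an algorithm that uses auxiliary randomness independent of $\omega$. It queries distinct variables $\omega_{k_1},\dots,\omega_{k_N}$, with $N<\infty$ almost surely. Each index, and the decision to stop, is determined by the auxiliary randomness and the previous answers. It then outputs a number $f\in[-1,1]$ determined by the same data. Let $\mathsf P$ and $\mathsf E$ refer to all the randomness. Put $F(\omega)=\mathsf E(f\mid\omega)$, and let $\delta_k$ be the probability that $\omega_k$ is queried.

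\begin{proposition}\label{tree}
Suppose that $|F(\omega)-F(\omega')|\le I_k(\omega)+r$ whenever $\omega$ and $\omega'$ differ only at $k$. Suppose also that $I_k\ge0$ and $\sum_kI_k(\omega)\le I$ for all $\omega$. Put $s^2=I\sup_k\delta_k+r\sum_k\delta_k$. Then
$$
\PP(|F-\EE F|>y)\le2\exp(-y^2/2s^2),\qquad y>0 .
$$
\end{proposition}
\begin{proof}
Let $\omega^*$ be an independent copy of $\omega$, and let $\omega^{[k]}$ be $\omega$ with $\omega_k$ replaced by $\omega_k^*$. For bounded measurable $\Psi$, the two-function inequality of \cite{OSSS} reads
\begin{equation}\label{osss}
|\operatorname{Cov}(F,\Psi)|\le\sum_k\delta_k\,\mathsf E\,|\Psi(\omega)-\Psi(\omega^{[k]})| .
\end{equation}
We recall its proof. Let $\omega^j$ equal $\omega^*$ at $k_1,\dots,k_j$ and $\omega$ elsewhere. Then $\omega^0=\omega$, while $\omega^N$ has law $\PP$ and is independent of $f$. Hence
$$
|\operatorname{Cov}(F,\Psi)|=\bigl|\mathsf E\,f\,(\Psi(\omega^0)-\Psi(\omega^N))\bigr|\le\sum_{j\ge1}\mathsf E\,\mathbf 1_{\{N\ge j\}}|\Psi(\omega^{j-1})-\Psi(\omega^j)| .
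$$
Condition on the auxiliary randomness and the first $j-1$ answers. These determine the event $\{N\ge j,\ k_j=k\}$. On this event, the pair $(\omega^{j-1},\omega^j)$ is conditionally distributed as $(\omega,\omega^{[k]})$. Summing over $j$ gives \eqref{osss}.

Take $\Psi=e^{zF}$ with $z\in\R$. We have $|e^x-e^{x'}|\le\frac12|x-x'|(e^x+e^{x'})$, and the pair $(\omega,\omega^{[k]})$ is exchangeable. Therefore
$$
\mathsf E\,|\Psi(\omega)-\Psi(\omega^{[k]})|\le|z|\,\EE\bigl[e^{zF}(I_k+r)\bigr].
$$
By \eqref{osss}, $|\operatorname{Cov}(F,e^{zF})|\le|z|s^2\,\EE e^{zF}$. In other words, $\Lambda(z)=\log\EE e^{z(F-\EE F)}$ satisfies $|\Lambda'(z)|\le s^2|z|$. So $\Lambda(z)\le s^2z^2/2$, and Chernoff's bound gives the claim.
\end{proof}

\section{Appendix II. Comparison of occupation densities}

Let $G$ and $G'$ be the densities \eqref{G} in the environments $\omega$ and $\omega'$.

\begin{proposition}\label{green}
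For every $\eta>0$ there is $C_\eta$ with the following property. If $\omega$ and $\omega'$ differ only at one site $k$, then $G'\le C_\eta T^\eta G+\psi$, where $\psi\ge0$ and $\|\psi\|_{L_1}\le C_\eta T^{-7}$.
\end{proposition}
\begin{proof}
Let $B=B(k,\rho)$, where $\rho\ge2\ell$ is a large constant depending on $\eta$. Primes refer to $\omega'$. In Steps 2 and 3 the constants may depend on $\rho$.

\emph{Step 1: the run before it enters $B$.} Jumps between points outside $B$ have the same rates in both environments. For $x\notin B$, let $\varkappa(x)=\int_B\wt K(x,y)\,dy$. By \eqref{h1},
$$
\min\{\varkappa(x),\varkappa'(x)\}\ge c\rho^d(1+|x-k|)^{-d-\gamma},\qquad |\varkappa(x)-\varkappa'(x)|\le C(1+|x-k|)^{-d-\gamma},
$$
with constants independent of $\rho$. The second bound holds because only jumps into $B(k,\ell)$ are affected. Fix $\rho$ so large that $|\varkappa-\varkappa'|\le\vartheta\min\{\varkappa,\varkappa'\}$, where $\vartheta=\min\{1/2,\eta/60\}$.

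Let $H(x,\cdot)$ be the expected occupation measure of a run from $x\notin B$ before it enters $B$. Let $\widehat X$ be the process outside $B$ with jumps into $B$ suppressed; it is the same for $\omega$ and $\omega'$. Then
$$
Hf(x)=E_x\int_0^\infty e^{-\lambda s-A_s}f(\widehat X_s)\,ds,\qquad A_s=\int_0^s\varkappa(\widehat X_t)\,dt .
$$
We have $A_s'\ge(1-\vartheta)A_s$. Distinguishing the cases $A_s\le20\log T$ and $A_s>20\log T$, we find $e^{-A_s'}\le T^{\eta/3}e^{-A_s}+T^{-10}$. Thus
\begin{equation}\label{H}
H'\le T^{\eta/3}H+H_0,
\end{equation}
where $H_0$ is a non-negative kernel of mass at most $T^{-9}$. The same holds with $H$ and $H'$ interchanged.

\emph{Step 2: the densities in $B$.} Let $\pi$ be the probability that the run visits $B$. Then $\pi=\int_B\varphi+\int_{B^c}\varphi\,H\varkappa$, so \eqref{H} gives
$$
\pi'\le CT^{\eta/3}\pi+CT^{-9}.
$$
Let $h=\lambda H1$ be the probability that a run ends before entering $B$. Decomposing at the last visit to $B$, we have
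$$
\pi=\int_BG(x)r(x)\,dx,\qquad r(x)=\lambda+\int_{B^c}\wt K(x,y)h(y)\,dy .
$$
By \eqref{H}, $h\le T^{\eta/3}h'+T^{-10}$. Since $r'\ge T^{-1}$, it follows that $r\le CT^{\eta/3}r'$.

A version of $G$ satisfies, at every point,
$$
G(x)\Bigl(\lambda+\int\wt K(x,y)\,dy\Bigr)=\varphi(x)+\int G(y)\wt K(y,x)\,dy .
$$
As $x$ ranges over $B$, each of $\varphi(x)$, $\wt K(y,x)$ and the bracket varies by a bounded factor. Hence $\sup_BG\le C\inf_BG$, and likewise for $G'$. Consequently,
$$
\sup_BG'\le\frac{C\pi'}{\int_Br'}\le\frac{CT^{2\eta/3}\pi}{\int_Br}+CT^{-8}\le CT^{2\eta/3}\inf_BG+CT^{-8}.
$$

\emph{Step 3: the densities outside $B$.} On $B^c$,
$$
G(z)\,dz=\int_{B^c}\Bigl(\varphi(y)+\int_BG(x)\wt K(x,y)\,dx\Bigr)H(y,dz)\,dy,
$$
and similarly for $G'$. Use Step 2, the bound $\wt K'\le C\wt K$ and \eqref{H}. The mass of $H'$ and the integral of $G$ are at most $T$. So the measure $G'\,dz$ is bounded by $CT^\eta G\,dz$ plus a non-negative measure of mass at most $CT^{-7}$. It remains to put $\psi=(G'-CT^\eta G)_+$.
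\end{proof}

\end{document}
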